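\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\DD{{\mathbb D}}
\def\HH{{\mathbb H}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\G{{\Gamma}}
\def\bs{\backslash}
\def\Acal{{\mathcal A}}
\def\Ecal{{\mathcal E}}
\def\Mcal{{\mathcal M}}

\newcommand\disc{\operatorname{disc}}
\newcommand\End{\operatorname{End}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\NS{\operatorname{NS}}
\newcommand\GL{\operatorname{GL}}
\newcommand\SL{\operatorname{SL}}
\newcommand\SO{\operatorname{SO}}
\newcommand\Sp{\operatorname{Sp}}
\newcommand\PGSp{\operatorname{PGSp}}
\newcommand\Spin{\operatorname{Spin}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
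\newtheorem{example}[theorem]{Example}
\newtheorem{setting}[theorem]{The setting}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\begin{document}

\title{Compact Shimura curves in the open Torelli locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the locus of Jacobians of smooth curves of genus three contains
compact Shimura curves. This answers affirmatively the question, which goes back
to Toledo, whether a closed complex geodesic of $\Acal_g$ can consist entirely of
Jacobians of smooth curves. Every such geodesic in genus three arises from our
construction, and the Shimura curves among them have a dense union.

We also prove that the locus of genus three curves with an elliptic subcover of
degree $d$ contains compact Shimura curves when $d\ge 5$, and contains no
complete curve when $d\le 4$.
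\end{abstract}

\maketitle

\section*{Introduction}
The coarse moduli space $\Acal_g$ of principally polarized complex abelian
varieties is locally symmetric, and so it has a distinguished class of algebraic
curves: the images of totally geodesic disks in Siegel space. We call these
\emph{geodesics}, and we call a geodesic \emph{closed} if it is compact. A
geodesic which passes through a CM point is a \emph{Shimura curve}. The Torelli
map makes the coarse moduli space $\Mcal_g$ of smooth curves a locally closed
subset of $\Acal_g$, the \emph{open Torelli locus}. For $g\ge 3$ this locus
contains many complete curves. Can one of them be a geodesic?

This question was studied by Toledo \cite{toledo}, who applied Miyaoka's
inequality to the surface fibered over a closed geodesic and thus excluded most
values of its curvature. M\"oller, Viehweg and Zuo \cite{mvz} later proved that
no closed geodesic lifts to the moduli \emph{stack} of smooth curves, and M\"oller
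\cite{moeller} studied the noncompact geodesics that lift. These results are
sometimes taken to account for all geodesics in the open Torelli locus (see for
instance the introduction of \cite{gm}). But the Torelli map of stacks ramifies
along the hyperelliptic locus, and a geodesic which meets that locus need not
lift; the role of this ramification is emphasized by Lu and Zuo \cite{lz}.
For geodesics that do not lift, the question has to our knowledge remained open.
Many Shimura curves are known to lie \emph{generically} in the Torelli locus
(see \cite{mo}, \cite{gm}, \cite{lz}), but a compact one is then allowed to pass
through products. On the other hand, complete curves in $\Mcal_3$ have been
constructed as ample sections or by explicit equations
(see \cite{flapan1}, \cite{gr}), which does not make them geodesic.

Our main result is that the answer is yes. The space $\Mcal_3$ contains compact
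Shimura curves, and every indefinite quaternion division algebra over $\QQ$
gives rise to some (Theorem \ref{thm:main}). Their union is dense in $\Mcal_3$
for the complex topology (Theorem \ref{thm:dense}), and every closed geodesic in
$\Mcal_3$ is obtained by our construction (Theorem \ref{thm:all}). Three is the
smallest possible genus, since $\Mcal_2$ is affine. We do not decide whether
there are further examples in genus $\ge 4$.

The construction is elementary. An abelian surface with a polarization of type
$(1,d)$ can be glued to an elliptic curve so as to give a principally polarized
threefold. If the elliptic curve does not map to the surface, then the threefold
is the Jacobian of a smooth curve unless the surface is a polarized product. The
polarized products form a hyperplane arrangement in a domain of type IV, and so we
need a compact Shimura curve which misses that arrangement. For $d\le 4$ the
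arrangement is the zero set of an automorphic form and no such curve exists. We
show that one exists for every $d\ge 5$. This also decides for which $d$ there is
a complete family of smooth genus three curves with an elliptic subcover of degree
$d$ (Theorem \ref{thm:five}).

Several ingredients have antecedents. The gluing is classical, see Frey and Kani
\cite{fk}; Flapan \cite{flapan2} has used it to produce complete families of
indecomposable abelian varieties as ample sections. The use of an automorphic
form to exclude complete families is due to Borcherds, Katzarkov, Pantev and
Shepherd-Barron \cite{bkps}. They, and later Debarre and Macr\`\i\ \cite{dm}, also
construct complete families of polarized $K3$-surfaces by first fixing the family
and then choosing a polarization that is well behaved on every fiber. We
proceed in the same order.

The paper is organized as follows. Section \ref{section:arr} describes the
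arrangement and gives two numerical criteria for avoiding it. Section
\ref{section:curves} introduces the compact curves to which they will be
applied, and Section \ref{section:glue} deals with the gluing. The main results
are in Section \ref{section:main}. The last two sections contain applications, to
elliptic subcovers and to Kodaira fibrations. The latter also explains how our
curves escape Miyaoka's inequality.

\section*{List of Notation}

\noindent
All varieties are over $\CC$.

\begin{itemize}
\item[$B_x$] The abelian surface attached to $x\in\DD_L$.
\item[$\DD_L$] The period domain of abelian surfaces polarized by $L$.
\item[$\DD_S$] The disk in $\DD_L$ on which $S$ is of type $(1,1)$.
\item[$E_\tau$] The elliptic curve attached to a point $\tau$ of the upper half-plane $\HH$.
\item[$\End^0$] The endomorphism algebra tensored with $\QQ$.
\item[$H,\Lambda$] A lattice of rank four, and the lattice $\wedge^2H^*$.
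\item[$L$] A primitive vector of $\Lambda$ with $L^2=2d>0$.
\item[$M$] A unimodular symplectic lattice of rank six which contains $H$.
\item[$Q_S, G_S$] The quaternion algebra attached to $S$, and its norm one group.
\item[$S$] An anisotropic sublattice of $\Lambda$ of signature $(1,2)$ which contains $L$.
\item[$Y(S,L,\tau)$] The closed geodesic of $\Acal_3$ of Definition \ref{def:Y}.
\end{itemize}

\tableofcontents

\section{The arrangement of split abelian surfaces}\label{section:arr}
Throughout, $H$ is an oriented free abelian group of rank four. The wedge product
makes $\Lambda:=\wedge^2H^*$ an even unimodular lattice of signature $(3,3)$, that
is, a sum of three hyperbolic planes, and $\SL(H_\QQ)\to\SO(\Lambda_\QQ)$ is the
spin covering.

Let $L\in\Lambda$ be primitive with $L^2=2d>0$. As an alternating form on $H$ it
has elementary divisors $(1,d)$. Denote by $\DD_L$ the Siegel space of complex
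structures on $H_\RR$ for which $L$ is a polarization. For $x\in\DD_L$ we write
$J_x$ for the complex structure and $B_x$ for the abelian surface
$(H_\RR,J_x)/H$. Thus $H^2(B_x,\ZZ)=\Lambda$, with its intersection form. As is
well known (see for instance \cite{gh}), the map $x\mapsto H^{2,0}(B_x)$
identifies $\DD_L$ with one of the two connected components of
\[
\{ [z]\in\PP(\Lambda_\CC)\, :\, z\cdot L=0,\ z\cdot z=0,\ z\cdot\bar z>0\}.
\]
The N\'eron--Severi group $\NS(B_x)$ is the orthogonal complement of $z$ in
$\Lambda$. A class $\Theta\in\NS(B_x)$ is ample if and only if $\Theta^2>0$ and
$\Theta\cdot L>0$.

\begin{definition}
We call $x\in\DD_L$, or the pair $(B_x,L)$, \emph{split} if $B_x$ contains an
elliptic curve $F$ with $L\cdot F=1$.
\end{definition}

In that case $L$ induces a principal polarization on $F$. So if $F'$ is the
complementary elliptic curve, then $B_x=F\times F'$ as a polarized variety
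(\cite{bl}, \S 5.3). Since $L^2=2d$, we find that
\begin{equation}\label{eq:split}
L=dF+F' \quad\text{in } \NS(B_x).
\end{equation}
The split points therefore form an arrangement of hyperplane sections of $\DD_L$,
namely the translates under the paramodular group $\Sp(H,L)$ of the set of
diagonal period matrices. Its image in $\Sp(H,L)\bs\DD_L$ is the Humbert surface
of discriminant one.

The next two lemmas exclude splitting in terms of a given sublattice of
$\NS(B_x)$. They do not require any knowledge of the rest of $\NS(B_x)$, and this
is what will allow us to apply them to all fibers of a family at once.

\begin{lemma}\label{lemma:theta}
If $\NS(B_x)$ contains a class $\Theta$ with $\Theta^2>0$ and
$0<\Theta\cdot L\le d$, then $x$ is not split.
\end{lemma}
\begin{proof}
The class $\Theta$ is ample. If $x$ were split, then \eqref{eq:split} would give
\[
\Theta\cdot L=d\,(\Theta\cdot F)+\Theta\cdot F'\ge d+1.\qedhere
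\]
\end{proof}

\begin{lemma}\label{lemma:index}
Let $S\subset\NS(B_x)$ be a sublattice which contains $L$ and is anisotropic over
$\QQ$. If $2d>|\disc S|$, then $x$ is not split.
\end{lemma}
\begin{proof}
Suppose that $F$ is an elliptic curve with $F\cdot L=1$, and write $F=f+f'$ with
$f\in S_\QQ$ and $f'\in \NS(B_x)_\QQ$ perpendicular to $S$. By the Hodge index
theorem $f'^2\le 0$, and since $F^2=0$ this gives $f^2\ge 0$. We have
$f\cdot L=1$, so that $f\not=0$, and hence $f^2>0$ because $S$ is anisotropic.
Now $f$ lies in the dual lattice of $S$. So $f^2$ is an integral multiple of
$1/|\disc S|$, and therefore $f^2\ge 1/|\disc S|$. A second application of the
Hodge index theorem yields
\[
1=(f\cdot L)^2\ge f^2L^2\ge 2d/|\disc S|,
\]
contrary to our assumption.
\end{proof}

\section{Compact curves in the arrangement complement}\label{section:curves}

\begin{setting}\label{set}
We are given a primitive sublattice $S\subset\Lambda$ of signature $(1,2)$ which is
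anisotropic over $\QQ$, and a primitive vector $L\in S$ with $L^2=2d\ge 4$. We let
$\DD_S$ be the set of $x\in\DD_L$ with $S\subset\NS(B_x)$.
\end{setting}

Every even lattice of rank three has a primitive embedding in $\Lambda$. Indeed,
write its Gram matrix as $a+a^t$ with $a$ integral, and send the $i$th basis vector
to $e_i+\sum_j a_{ij}f_j$, where the $(e_i,f_i)$ are standard bases of three
orthogonal hyperbolic planes. So it will be enough to prescribe $S$ as an abstract
lattice.

The orthogonal complement $T$ of $S$ in $\Lambda$ has signature $(2,1)$, and
$\DD_S=\DD_L\cap\PP(T_\CC)$ is a disk. By Witt's theorem $T_\QQ$ is isomorphic to
$S_\QQ$ with the sign of the form reversed. Hence $S_\QQ$ and $T_\QQ$ have the same
even Clifford algebra $Q_S$. It is an indefinite quaternion algebra, and it is a
division algebra because $S$ is anisotropic. The pointwise stabilizer of $S$ in
$\SL(H_\QQ)$ is the algebraic group
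\[
G_S:=\Spin(T_\QQ)=\SL_1(Q_S),
\]
and $G_S(\RR)\cong\SL_2(\RR)$ acts transitively on $\DD_S$. For $x\in\DD_S$, the
transformation $J_x$ has determinant one and fixes every class of type $(1,1)$, so
that $J_x\in G_S(\RR)$. In particular $\DD_S$ is totally geodesic in $\DD_L$. As
$Q_S$ is a division algebra, every arithmetic subgroup of $G_S$ acts on $\DD_S$
with compact quotient.

The representation $H_\CC$ of $G_S$ is the sum of two copies of the spin
representation. So $H_\QQ$ is a one-dimensional vector space over $Q_S$. The
commutant of $Q_S$ in $\End(H_\QQ)$ is again isomorphic to $Q_S$, and it commutes
with $J_x$. We thus have an embedding
\[
Q_S\hookrightarrow \End^0(B_x)\qquad\text{for every } x\in\DD_S.
\]
For all but countably many $x\in\DD_S$ we have $\NS(B_x)=S$. Such a $B_x$ contains
no elliptic curve, since $S$ is anisotropic, and so it is simple with
$\End^0(B_x)\cong Q_S$.

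\begin{lemma}\label{lemma:hom}
Let $x\in\DD_S$ and let $E$ be an elliptic curve with $\Hom(E,B_x)\not=0$. Then
$k:=\End^0(E)$ is an imaginary quadratic field which splits $Q_S$, and $B_x$ is
isogenous to $E^2$. In particular $\NS(B_x)$ has rank four.
\end{lemma}
\begin{proof}
The space $\Hom(E,B_x)_\QQ$ is a nonzero vector space over the division algebra
$Q_S$, and so its dimension over $\QQ$ is at least four. Its dimension over $k$ is
the multiplicity of $E$ in $B_x$ up to isogeny, which is at most two. Hence
$[k:\QQ]=2$ and the multiplicity is two. The resulting two-dimensional module over
$Q_S\otimes k$ shows that $k$ splits $Q_S$.
\end{proof}

\begin{definition}
We call the pair $(S,L)$ \emph{admissible} if no point of $\DD_S$ is split.
\end{definition}

There are admissible pairs for every quaternion algebra, and also for every
$d\ge 5$.

\begin{proposition}\label{prop:algebra}
Let $Q$ be an indefinite quaternion division algebra over $\QQ$. There exist a
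lattice $S$ with $Q_S\cong Q$ and vectors $L\in S$ with $L^2$ arbitrarily large
such that $(S,L)$ is admissible.
\end{proposition}
\begin{proof}
Take for $S$ the elements of trace zero in an order of $Q$, with $v^2$ equal to
twice the reduced norm of $v$. This lattice is even and anisotropic of signature
$(1,2)$, and its even Clifford algebra is $Q$. Choose a basis $v_0,v_1,v_2$ of $S$
with $v_0^2>0$. The vector $L:=nv_0+v_1$ is primitive, and $L^2$ tends to infinity
with $n$. As soon as $L^2>|\disc S|$, Lemma \ref{lemma:index} applies to every
$x\in\DD_S$.
\end{proof}

\begin{proposition}\label{prop:degree}
For every $d\ge 5$ there are admissible pairs $(S,L)$ with $L^2=2d$. These can be
chosen so that $Q_S$ runs over infinitely many isomorphism classes.
\end{proposition}
\begin{proof}
The number $\Delta:=d^2-4d=(d-2)^2-4$ is positive and not a square. Let $p$ be a
prime which is inert in $\QQ(\sqrt\Delta)$, and let $S$ be the lattice with basis
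$L,\Theta,N$ and Gram matrix
\[
\begin{pmatrix} 2d & d & 0\\ d & 2 & 0\\ 0 & 0 & -2p\end{pmatrix}.
\]
Over $\QQ$ the quadratic form $\frac12v^2$ on $S$ is equivalent to
$u_0^2-\Delta u_1^2-pu_2^2$. So $S$ has signature $(1,2)$, and its even Clifford
algebra is the quaternion algebra $(\Delta,p)$. As $p$ is inert, this algebra is
ramified at $p$, and hence $S$ is anisotropic. We have $\Theta^2=2$ and
$\Theta\cdot L=d$, so that Lemma \ref{lemma:theta} applies to every $x\in\DD_S$.
There are infinitely many inert primes, whereas a quaternion algebra is ramified at
only finitely many. This proves the last assertion.
\end{proof}

\section{Gluing in an elliptic curve}\label{section:glue}
Let $L\in\Lambda$ be primitive with $L^2=2d\ge 4$, and let $H'$ be $\ZZ^2$ equipped
with $d$ times its standard alternating form. The discriminant groups of $(H,L)$
and of $H'$ are both isomorphic to $(\ZZ/d)^2$, and each carries a nondegenerate
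alternating form with values in $\QQ/\ZZ$. We choose an anti-isometry between them.
Its graph defines a unimodular symplectic overlattice
\[
M\supset H\oplus H',
\]
in which $H$ and $H'$ are primitive. Any two choices differ by an element of
$\SL(H')$, because $\SL_2(\ZZ)\to\SL_2(\ZZ/d)$ is onto.

A point $\tau\in\HH$ defines a complex structure on $H'_\RR$, and hence an elliptic
curve $E_\tau$. For $(x,\tau)\in\DD_L\times\HH$ we endow $M_\RR$ with the direct sum
of the two complex structures. This makes $A_{x,\tau}:=M_\RR/M$ a principally
polarized abelian threefold. It contains $B_x$ and $E_\tau$ as complementary
abelian subvarieties, and its polarization restricts to $L$ on $B_x$ and has degree
$d$ on $E_\tau$.

Conversely, if a principally polarized threefold contains an elliptic curve of
degree $d$, then the complementary surface has a polarization of type $(1,d)$
(\cite{bl}, \S 12.1), and the threefold is of the form $A_{x,\tau}$. Let
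$\G_d$ be the group of elements of $\Sp(H,L)\times\SL(H')$ which preserve $M$. It
has finite index, and we have a morphism
\begin{equation}\label{eq:pi}
\pi_d:\G_d\bs(\DD_L\times\HH)\to\Acal_3 .
\end{equation}
Being induced by an inclusion of Shimura data, $\pi_d$ is finite.

By a theorem of Oort and Ueno \cite{ou}, a principally polarized abelian threefold
is the Jacobian of a smooth curve if and only if it is not a polarized product.
A product of dimension three has an elliptic factor. Hence \emph{$\Mcal_3$ is
the set of points of $\Acal_3$ for which the threefold contains no elliptic curve of
degree one}. It is Zariski open in $\Acal_3$.

\begin{lemma}\label{lemma:glue}
If $x$ is split, then $A_{x,\tau}\notin\Mcal_3$. If $x$ is not split and
$\Hom(E_\tau,B_x)=0$, then $A_{x,\tau}\in\Mcal_3$.
\end{lemma}
\begin{proof}
The first assertion is clear. For the second, write $A$ for $A_{x,\tau}$ and
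suppose that $F\subset A$ is an elliptic curve of degree one. The quotient $A/B_x$
is isogenous to $E_\tau$, and $A/E_\tau$ is isogenous to $B_x$. Since
$\Hom(E_\tau,B_x)=0$, the curve $F$ maps to zero in one of these quotients. If
$F\subset B_x$, then $x$ is split. If $F=E_\tau$, then $d=1$. Both are excluded.
\end{proof}

\begin{definition}\label{def:Y}
For $(S,L)$ as in \ref{set} and $\tau\in\HH$, we denote by $Y(S,L,\tau)$ the image
of $\DD_S\times\{\tau\}$ in $\Acal_3$.
\end{definition}

We let $G_S$ act trivially on $H'$, so that it becomes a $\QQ$-subgroup of
$\Sp(M_\QQ)$. The disk $\DD_S\times\{\tau\}$ is an orbit of $G_S(\RR)$, and the
complex structure at each of its points normalizes this group. So it is totally
geodesic in the Siegel space of $M$. The stabilizer of $M$ in $G_S$ is arithmetic,
and hence acts on the disk with compact quotient. Thus $Y(S,L,\tau)$ is a closed
geodesic.

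If $E_\tau$ has complex multiplication, then this geodesic contains a dense set of
CM points, namely those for which $\NS(B_x)$ has rank four. It is then a compact
Shimura curve, that is, a special subvariety of dimension one
(\cite{moonen}, Theorem 4.3).

\begin{proposition}\label{prop:inside}
Let $(S,L)$ be admissible. There is a finite set of elliptic curves, each with
complex multiplication by a field that splits $Q_S$, such that
$Y(S,L,\tau)\subset\Mcal_3$ whenever $E_\tau$ is not isomorphic to one of them.
\end{proposition}
\begin{proof}
Let $P$ be the quotient of $\DD_S\times\HH$ by its stabilizer in $\G_d$. It is an
algebraic surface with a morphism to $\Acal_3$, and the preimage $R\subset P$ of
$\Acal_3-\Mcal_3$ is Zariski closed. Let $(x,\tau)$ represent a point of $R$. Since
$x$ is not split, Lemma \ref{lemma:glue} shows that $\Hom(E_\tau,B_x)\not=0$. By
Lemma \ref{lemma:hom}, $E_\tau$ then has complex multiplication by a field that
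splits $Q_S$, and $\NS(B_x)$ has rank four. This leaves only countably many
possibilities for $\tau$ and for $x$. So $R$ is countable, and being Zariski closed,
it is finite. The elliptic curves which occur at the points of $R$ form the
required set.
\end{proof}

\section{Closed geodesics in genus three}\label{section:main}

\subsection{Existence}
We now combine the two preceding sections.

\begin{theorem}\label{thm:main}
Let $Q$ be an indefinite quaternion division algebra over $\QQ$ and let $E$ be an
elliptic curve. There is a closed geodesic $Y$ of $\Acal_3$ such that every point
of $Y$ is the Jacobian of a smooth curve, and is isogenous to the product of $E$
with an abelian surface that has multiplication by $Q$. If $E$ has complex
multiplication, then $Y$ is a compact Shimura curve.
\end{theorem}
\begin{proof}
By Proposition \ref{prop:algebra} there is an admissible pair $(S,L)$ with
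$Q_S\cong Q$. The isogeny class of $E$ contains infinitely many isomorphism
classes. So we can choose $\tau$ such that $E_\tau$ is isogenous to $E$ and does not
belong to the finite set of Proposition \ref{prop:inside}. Then
$Y:=Y(S,L,\tau)$ has the stated properties.
\end{proof}

\begin{example}
Take $d=5$ and $p=2$ in the proof of Proposition \ref{prop:degree}, so that $S$ has
Gram matrix
\[
\begin{pmatrix} 10 & 5 & 0\\ 5 & 2 & 0\\ 0 & 0 & -4\end{pmatrix}.
\]
Then $Q_S=(5,2)$ is the quaternion algebra of discriminant $10$. The prime $5$
splits in $\QQ(\sqrt{-1})$, and so this field does not split $Q_S$. It follows from
Proposition \ref{prop:inside} that $Y(S,L,\sqrt{-1})$ is a compact Shimura curve in
$\Mcal_3$. It parametrizes smooth curves of genus three with a map of degree five
onto the elliptic curve $y^2=x^3-x$.
\end{example}

\subsection{There are no others}
We use Moonen's description of the totally geodesic subvarieties of $\Acal_g$
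(\cite{moonen}, Theorem 4.3; see also \cite{mo}). Such a subvariety is the image of
$X_1^+\times\{x_2\}$ for some Shimura subdatum whose adjoint datum is a product
$(G_1,X_1)\times(G_2,X_2)$. Here $X_1^+$ is a connected component of $X_1$ and
$x_2\in X_2$.

\begin{theorem}\label{thm:all}
Every compact totally geodesic subvariety of $\Acal_3$ which has positive dimension
and lies in $\Mcal_3$ is of the form $Y(S,L,\tau)$ with $(S,L)$ admissible.
\end{theorem}
\begin{proof}
Call the subvariety $Y$. Complete subvarieties of $\Mcal_3$ have dimension at most
one \cite{diaz}, and so $X_1^+$ is a disk. The simply connected cover $G$ of $G_1$
is therefore the restriction of scalars of $\SL_1(Q)$, where $Q$ is a quaternion
algebra over a totally real field $K$ that is split at exactly one real place
$\sigma_1$. This group acts on the six-dimensional symplectic space $V$ which
underlies the Hodge structures.

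We first show that $K=\QQ$. The Hodge cocharacter has only two weights on $V_\CC$.
So the factor of $G_\CC$ indexed by $\sigma_1$ acts through a sum of trivial and
standard representations, and by Galois conjugation the same holds for every
factor. Each irreducible constituent of $V_\CC$ is thus a tensor product $V_I$ of
standard representations, indexed by a set $I$ of real places of $K$. We have
$|I|\le 2$, since $\dim V=6$. The multiplicity of $V_I$ depends only on the Galois
orbit of $I$. The standard representation of the factor at $\sigma_1$ is of real
type, those of the compact factors are of quaternionic type, and a constituent of
quaternionic type of a real representation has even multiplicity.

Suppose that $K\not=\QQ$, and choose a constituent $V_I$ with $\sigma_1\in I$. If
$|I|=2$, then $V_I$ is quaternionic of dimension four. If $I=\{\sigma_1\}$, then
$V_I$ is conjugate to a quaternionic $V_{\{\sigma_2\}}$, and both occur at least
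twice. In either case $\dim V\ge 8$, which is absurd. So $K=\QQ$, and since $Y$ is
compact, $Q$ is a division algebra. The orthogonal complement $W$ of the fixed
subspace $V^G$ is then a nonzero vector space over $Q$, so that $\dim W=4$ and
$\dim V^G=2$.

The image of $G$ is normal in the group of the Shimura subdatum. Hence $W$ and
$V^G$ are Hodge substructures at each point of the disk, and the Hodge structure on
$V^G$ is constant. It defines an elliptic curve $E_\tau$ contained in every
member of $Y$. Its degree $d$ is at least two, because $Y\subset\Mcal_3$. By Section
\ref{section:glue} we may identify the integral points of $W$, with their
alternating form, with $(H,L)$. The disk then takes the form
$\DD\times\{\tau\}$, where $\DD\subset\DD_L$ is an orbit of $G(\RR)$.

Let $S\subset\Lambda$ be the lattice of $G$-invariants and let $T$ be its orthogonal
complement. The $G$-module $\wedge^2W^*$ is the sum of the adjoint representation and
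three trivial ones. So $S$ is primitive of rank three and contains $L$, and
$T_\QQ$ is the adjoint representation. The form on $T_\QQ$ is proportional to the
Killing form and is therefore anisotropic. By Witt's theorem, so is the form on
$S_\QQ$.

For $x\in\DD$, the Hodge torus of $x$ normalizes $G$, and so $S$ and $T$ are Hodge
substructures of $\Lambda$. The line $H^{2,0}(B_x)$ thus lies in $S_\CC$ or in
$T_\CC$. In the first case it would be fixed by $G$, and $\DD$ would be a point.
So it lies in $T_\CC$. This shows that $S$ has signature $(1,2)$ and that
$\DD=\DD_S$. Hence $Y=Y(S,L,\tau)$, and $(S,L)$ is admissible by the first assertion
of Lemma \ref{lemma:glue}.
\end{proof}

\subsection{Density}
A special subvariety of $\Acal_g$ is \emph{strongly special} if its defining
group has semisimple image in $\PGSp_{2g}$ and lies in no proper
parabolic subgroup defined over $\QQ$. Clozel and Ullmo \cite{cu} proved the
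following. Every sequence $(Z_n)$ of strongly special subvarieties has a
subsequence along which the canonical probability measures converge weakly to that
of a special subvariety $Z$, and along which $Z_n\subset Z$ for $n$ large.

\begin{theorem}\label{thm:dense}
The union of the compact Shimura curves contained in $\Mcal_3$ is dense in
$\Mcal_3$ for the complex topology.
\end{theorem}
\begin{proof}
By Proposition \ref{prop:algebra} there is a sequence of admissible pairs $(S,L_n)$
with $L_n^2=2d_n$ tending to infinity. Let $Z_n\subset\Acal_3$ be the image of
$\DD_S\times\HH$ under the gluing defined by $L_n$. It is the special surface
attached to the subgroup of $Q_S^\times\times\GL_2$ on which the reduced norm equals
the determinant. This group has semisimple image in $\PGSp_6$. Its only nonzero
proper invariant subspaces over $\QQ$ are $H_\QQ$ and $H'_\QQ$, and neither is
isotropic. So $Z_n$ is strongly special. After passing to a subsequence, we obtain
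a special subvariety $Z$ as above.

We claim that $Z=\Acal_3$. Let $A$ be a Hodge generic member of $Z$. A very general
member of $Z_n$ is isogenous to the product of a simple surface and an elliptic curve,
and has endomorphism algebra $Q_S\times\QQ$. It contains exactly one elliptic curve,
whose degree is $d_n$. If $A$ were not simple, then it would contain an elliptic
curve, of degree $d$ say. Every member of $Z$ would then contain an elliptic curve
of degree $d$, which is impossible because $d_n\to\infty$. So $\End^0(A)$ is a
division algebra. It embeds in $Q_S\times\QQ$, and projection onto the second factor
shows that $\End^0(A)=\QQ$. An abelian threefold with this property has Hodge group
$\Sp_6$ \cite{mz}. This proves the claim.

It follows that every nonempty open subset $U$ of $\Mcal_3$ meets $Z_n$ for some $n$.
The points $\tau\in\HH$ for which $E_\tau$ has complex multiplication and avoids a
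given finite set of isomorphism classes are dense in $\HH$. So by Proposition
\ref{prop:inside}, $U$ meets a compact Shimura curve $Y(S,L_n,\tau)$ contained in
$\Mcal_3$.
\end{proof}

\section{Application to curves with an elliptic subcover}\label{section:sub}
For $d\ge 2$, let $\Ecal_d\subset\Mcal_3$ be the locus of curves which admit a map of
degree $d$ to an elliptic curve that does not factor through an isogeny of degree
$>1$. Equivalently, the Jacobian contains an elliptic curve of degree $d$. So
$\Ecal_d$ is the intersection of $\Mcal_3$ with the image of the morphism $\pi_d$ of
\eqref{eq:pi}, and it has dimension four.

We need a theorem of Gritsenko and Nikulin (\cite{gn}, see also \cite{cg}). For
$d=1,2,3,4$ there is a holomorphic modular form for the paramodular group of type
$(1,d)$, with a multiplier system of finite order, which vanishes precisely on the
translates of the set of diagonal period matrices. Its weight is
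$5$, $2$, $1$, $\frac12$ respectively.

\begin{theorem}\label{thm:five}
If $d\ge 5$, then $\Ecal_d$ contains infinitely many compact Shimura curves. If
$d\le 4$, then $\Ecal_d$ contains no complete curve.
\end{theorem}
\begin{proof}
Let $d\ge 5$. By Propositions \ref{prop:degree} and \ref{prop:inside}, the locus
$\Ecal_d$ contains compact Shimura curves $Y(S,L,\tau)$ for infinitely many
isomorphism classes of algebras $Q_S$. These curves are distinct, since $Q_S$ is the
endomorphism algebra of the two-dimensional isogeny factor of a very general member.

Now let $d\le 4$ and suppose that $\Ecal_d$ contains a complete curve. As $\pi_d$ is
finite, there is a complete irreducible curve $C\subset \G_d\bs(\DD_L\times\HH)$
with $\pi_d(C)\subset\Mcal_3$. Consider the finite morphism
\[
\G_d\bs(\DD_L\times\HH)\to \big(\Sp(H,L)\bs\DD_L\big)\times \big(\SL_2(\ZZ)\bs\HH\big).
\]
Its second component is constant on $C$, because the $j$-line is affine. By Lemma
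\ref{lemma:glue}, the image of $C$ under the first component contains no split
point. So the Gritsenko--Nikulin form has no zero on this image, and a power of that
form trivializes a positive power of the Hodge line bundle there. The Hodge line
bundle is ample on the Baily--Borel compactification. Hence the first component is
constant on $C$ as well, and this is a contradiction.
\end{proof}

The same arguments show that the moduli space of nonsplit abelian surfaces with a
polarization of type $(1,d)$ contains a complete curve if and only if $d\ge 5$.

\section{Application to Kodaira fibrations}\label{section:kodaira}
Let $Y=Y(S,L,\tau)$ be contained in $\Mcal_3$. Denote by $\G$ the group of elements
of $G_S(\QQ)$ that preserve $M$ and act trivially on $M/3M$. It is torsion free, and
$\tilde Y:=\G\bs\DD_S$ is a compact Riemann surface which maps to the fine moduli
space $\Acal_3[3]$ of threefolds with a level three structure. The corresponding
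moduli space of curves $\Mcal_3[3]$ is a double cover of an open subset of
$\Acal_3[3]$, branched along the hyperelliptic locus. Let $C$ be a connected
component of the normalization of $\tilde Y\times_{\Acal_3[3]}\Mcal_3[3]$. It is a
compact curve of degree $m\le 2$ over $\tilde Y$, and it carries a smooth family of
genus three curves $X\to C$. The Jacobians of this family are pulled back from
$\tilde Y$, and so its monodromy group has index at most two in $\G$. Theorem
\ref{thm:main} therefore implies:

\begin{corollary}
Let $Q$ be an indefinite quaternion division algebra over $\QQ$. There is a Kodaira
fibration of fiber genus three whose period map has a compact Shimura curve as its
image, and whose monodromy group in $\Sp_6(\ZZ)$ is a cocompact arithmetic Fuchsian
group in $\SL_1(Q)$. The fibers whose Jacobian has complex multiplication lie over a
dense subset of the base.
\end{corollary}

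\begin{remark}
We can now see why the negative results mentioned in the introduction do not apply.
Put $\kappa:=2g(\tilde Y)-2$ and let $r$ be the number of branch points of
$C\to\tilde Y$. The Hodge bundle on $\tilde Y$ is the sum of a trivial line bundle and
two line bundles of degree $\kappa/2$, so that it has degree $m\kappa$ on $C$. The
canonical bundle of $C$ has degree $m\kappa+r$. Since all fibers are smooth, Noether's
formula gives
\[
c_2(X)=4(m\kappa+r),\qquad c_1^2(X)=12m\kappa+8(m\kappa+r),
\]
and hence
\[
\frac{c_1^2(X)}{c_2(X)}=2+\frac{3m\kappa}{m\kappa+r}.
\]
If $r$ were zero, this ratio would be $5$, in violation of Miyaoka's inequality. So
the cover is branched, and in fact $m=2$ and $r\ge 4\kappa$.

On the other hand, the branch points are zeros of Igusa's modular form of weight $18$,
which defines the hyperelliptic locus \cite{igusa}. This form does not vanish
identically on $\tilde Y$, because the hyperelliptic locus is affine. So
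$r\le 18\kappa$, and we find that $c_1^2(X)/c_2(X)\ge 23/10$, with equality precisely
when $\tilde Y$ meets the hyperelliptic locus transversally.
\end{remark}

\begin{problem}
Does $\Mcal_g$ contain a closed geodesic of $\Acal_g$ for some $g\ge 4$? By \cite{mvz}
such a geodesic would have to meet the hyperelliptic locus. Our construction depends
on the fact that every indecomposable principally polarized abelian threefold is a
Jacobian, and it gives no information about this case.
\end{problem}

\end{document}
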